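# Khovanov–Rozansky Homology and the Equation det A = f

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a reduced complex plane curve germ. We prove that the $\mathfrak{sl}_N$ Khovanov–Rozansky homology of its link, with its two gradings collapsed to one, is the compactly supported cohomology of an explicit affine variety: the $N\times N$ matrices of determinant $f$ over a large truncation of $\mathbb C[\![x,y]\!]$, modulo $\mathrm{SL}_N$. In particular, the equation $ad-bc=f$ computes the Khovanov homology of every algebraic link. The variety is a finite-dimensional model for the Quot scheme of rank-one torsion-free quotients of $N$ copies of the local ring. The proof passes from the compactified Jacobian to a variety of Stokes flags by WKB analysis, and from there to Soergel bimodules by Springer theory. It uses no purity or paving hypothesis on the compactified Jacobian.

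## 1. Introduction

### 1.1.

Let $f\in\mathbb C[x,y]$ define a reduced curve germ at the origin, with complete local ring $R$, Milnor number $\mu$, and link $L_f$. Fix $N\ge1$, put $\mathfrak m=(x,y)$, and consider the affine scheme
$$W_k=\{A\in \mathrm{Mat}_N(\mathbb C[x,y]/\mathfrak m^k)\mid \det A=f\}.$$
If $f\notin\mathfrak m^k$, then $\mathrm{SL}_N(\mathbb C)$ acts freely on $W_k$ by right multiplication, as one sees by multiplying $Ag=A$ by the adjugate of $A$. Let $\mathcal D_k=W_k/\mathrm{SL}_N$.

Write $\mathrm{KR}_N^{h,j}$ for unreduced $\mathfrak{sl}_N$ link homology [KR] in homological degree $h$ and quantum degree $j$, normalized as in Appendix A. For $N=2$, it is Khovanov homology. Coefficients are complex throughout.

**Theorem 1.** *For any $f$, $N$, and $k\ge2\mu+2$, the scheme $\mathcal D_k$ is irreducible of dimension $d=(N^2-1)\big(\binom{k+1}2-1\big)$, and for all $i$,*
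$$\mathrm H_c^{2d-i}(\mathcal D_k)\simeq\bigoplus_{j-h\,=\,i+(N-1)(\mu-1)}\mathrm{KR}_N^{h,j}(L_f).$$

In particular, the compactly supported Betti numbers of $\mathcal D_k$ are topological invariants of the germ.

### 1.2.

Taking cokernels identifies matrices over $\mathbb C[\![x,y]\!]$ of determinant $f$, up to right multiplication, with rank-one torsion-free quotients of $R^N$. So Theorem 1 belongs to the program of computing link invariants from Hilbert and Quot schemes of $R$.

That program began with the Oblomkov–Shende conjecture on the HOMFLYPT polynomial [OS], proved by Maulik [Ma]. Oblomkov–Rasmussen–Shende proposed a lift to triply graded homology [ORS], from which $\mathfrak{sl}_N$ homology should arise through further differentials. For torus knots, candidates for these were given in [GORS]. Kivinen–Trinh proposed a Quot version of the ORS Conjecture and proved it for two families of torus links [KT]; see also [Ki]. Su has since found a branch where both versions, which are stated with virtual weight polynomials, fail [Su].

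Theorem 1 holds for all germs and concerns actual cohomology groups. It also reaches $\mathfrak{sl}_N$ homology directly, with no differential to construct. We know of no earlier description of the Khovanov homology of a general algebraic link in terms of $R$. Other geometric models, such as [SS, CK], start from a braid or a diagram.

### 1.3.

The proof has three steps. Take $f$ to be a Weierstrass polynomial of degree $n$ in $y$. Let $G=\mathrm{GL}_n$, with Lie algebra $\mathfrak g$ and nilpotent cone $\mathcal N$. Let
$$\mathcal N^{\rm gen}=\{(\nu,v_1,\dots,v_N)\in\mathcal N\times(\mathbb C^n)^N\mid \text{the $v_i$ generate $\mathbb C^n$ under $\nu$}\},$$
and let $\mathcal K$ be the $!$-pushforward of the constant sheaf along $\mathcal N^{\rm gen}\to\mathcal N$. For a stack with a map $\nu:Y\to[\mathcal N/G]$, put
$$\mathcal H^*(Y)=\mathrm H^*(Y,\nu^*\mathcal K).$$
For a $G$-scheme $Y$ over $\mathcal N$, we abbreviate $\mathcal H^*([Y/G])$ to $\mathcal H^*(Y)$.

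Let $c$ be the $x$-adic valuation of the discriminant of $f$. Fix $m>2c$, and let $Z_m$ be the scheme of $\varphi\in\mathfrak g[x]/x^m$ with characteristic polynomial $\chi(\varphi)=f$. It maps to $\mathcal N$ by $\varphi\mapsto\varphi(0)$. In Section 2, using the compactified Jacobian, we prove:

**Theorem 2.** *For $k\geq2\mu+2$, the scheme $\mathcal D_k$ is irreducible of dimension $d$, and*
$$\mathrm H_c^{2d-i}(\mathcal D_k)\simeq\mathcal H^{\mu-1+2nN-i}(Z_m).$$

Let $\beta$ be a positive braid on $n$ strands, written as the product of the positive lifts of permutations $w_1,\dots,w_\ell$. Following [Tr], let $X(\beta)$ parametrize a unipotent $u\in G$ and complete flags $F_0,\dots,F_\ell$ in $\mathbb C^n$ such that $F_\ell=u^{-1}F_0$ and $(F_{j-1},F_j)$ has relative position $w_j$. Let $q:X(\beta)\to\mathcal N$ be $\frac1{2\pi i}\log u$. The roots of $f$ trace a positive braid $\beta_f$ with $c$ crossings and closure $L_f$. In Sections 3–4, we prove:

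**Theorem 3.** *For $\beta=\beta_f$, the map $q$ is smooth of relative dimension $c$, and $\mathcal H^*(Z_m)\simeq\mathcal H^*(X(\beta_f))$.*

A comparison of this kind, between affine Springer fibers and braid varieties, was proposed in [STZ, Tr]. The homogeneous case is studied in [BBMY]. Our proof borrows monotone paths from [KNPS] and the use of boundary metrics from [Do]. Finally, in Section 5, we prove:

**Theorem 4.** *Let $\beta$ be any positive braid with $n$ strands, $c$ crossings, and closure $L$. Then*
$$\mathrm{Hom}_G^{2nN-n-c-i}(q_!\mathbb C,\mathcal K)\simeq\bigoplus_{j-h\,=\,i+(N-1)(c-n)}\mathrm{KR}_N^{h,j}(L).$$

This is an $\mathfrak{sl}_N$ counterpart of the constructions of triply graded homology in [WW, Tr]. It can be viewed as a sheaf-theoretic form of the annular evaluation of [QRS].

### 1.4.

Theorem 1 recovers the grading $j-h$, but not $h$ and $j$ separately. This is the grading that survives in symplectic Khovanov homology [SS, AS], and the theorem resembles the conjecture of [BFLN] relating contact loci to Floer homology. Section 6 gives examples suggesting that the gap filtration of [KT] supplies the second grading. We do not prove this, and we make no claim about torsion.

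## 2. Matrices and Compactified Jacobians

### 2.1.

In this section we prove Theorem 2. Changing coordinates or multiplying $f$ by a unit does not change $\mathcal D_k$. So we assume from now on that $f\in\mathbb C\{x\}[y]$ is monic of degree $n\ge2$, with $f(0,y)=y^n$. For a smooth germ, we use $y^2-x$.

Let $S=\prod_{i=1}^b\mathbb C[\![\varpi_i]\!]$ be the normalization of $R$. Let $\delta=\dim S/R$, and let $T=\mathbb G_m^b\subseteq S^\times$. The formulas of Milnor and Teissier give
$$\mu-1=2\delta-b=c-n.\tag{2.1}$$

### 2.2.

An *affine bundle* is a torsor under a vector bundle. A *tower* is the inverse limit of a sequence of affine bundles. Towers are stable under base change and, by descent to finite levels, under composition. The next lemma is a standard cancellation argument; compare [BKV]. We write $\omega$ for the dualizing complex.

**Lemma 2.1.** *Let $Y,Y'$ be quotient stacks of finite type, and suppose that some stack $U$ is a tower over both.*

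1. *If $Y$ is irreducible, then so is $Y'$, and $\mathrm H^*(Y,\omega[-2\dim Y])\simeq\mathrm H^*(Y',\omega[-2\dim Y'])$.*
2. *If $Y,Y'$ have maps to $[\mathcal N/G]$ that agree on $U$, then $\mathcal H^*(Y)\simeq\mathcal H^*(Y')$.*

*Proof.* Write $U=\lim Y_i=\lim Y_j'$. By finite presentation, there are surjections $Y_{i'}\to Y_j'\to Y_i\to Y'$ in which the composite of two consecutive maps is a transition map. In case (2), we may take them over $[\mathcal N/G]$.

These maps are smooth. Indeed, a point of the source with values in an affine scheme lifts to $U$, and $U$ is formally smooth over the target. So they induce pullbacks on both kinds of cohomology. Pullback along an affine bundle is an isomorphism. Hence both composites induce isomorphisms, and so does each of the three maps. ∎

### 2.3.

We need two forms of finite determinacy. Both are functorial in a $\mathbb C$-algebra $\Lambda$ of coefficients. Let $W$ be the scheme of $N\times N$ matrices over $\mathbb C[\![x,y]\!]$ with determinant $f$.

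**Lemma 2.2.** *For $k\ge2\mu+2$, there is an $\mathrm{SL}_N$-equivariant isomorphism $W\times\mathfrak m^k\simeq W_k\times\mathrm{Mat}_N(\mathfrak m^k)$, where $\mathfrak m^k$ is taken in $\mathbb C[\![x,y]\!]$.*

*Proof.* We follow Tougeron's argument. Let $f_1,f_2$ be the partial derivatives of $f$. Since $\mathfrak m^\mu\subseteq(f_1,f_2)$, we can write any $g\in\mathfrak m^k$ as $\sum g_{ij}f_if_j$, with $g_{ij}\in\mathfrak m^2$ depending linearly and continuously on $g$.

Consider the automorphism $\psi$ that adds $\sum_ju_{ij}f_j$ to the $i$th coordinate, where $u_{ij}\in\mathfrak m^2$. By Taylor's formula, $f\circ\psi=f+g$ follows from a system of the form
$$u_{ij}=g_{ij}+(\text{terms of order at least two in }u).$$
This is an $\mathfrak m$-adic contraction, so it defines $\psi=\psi_g$ algebraically in $g$. The map $(A,g)\mapsto A\circ\psi_g$ identifies $W\times\mathfrak m^k$ with the scheme of matrices whose determinant is $f$ modulo $\mathfrak m^k$. ∎

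Let $Z\subseteq Z^{(m)}\subseteq\mathfrak g[\![x]\!]$ be defined by $\chi(\varphi)=f$ and $\chi(\varphi)\equiv f\bmod x^m$, respectively. Thus $Z^{(m)}$ is a tower over $Z_m$.

**Lemma 2.3.** *There is a $G$-equivariant retraction $\varphi\mapsto\varphi^\sharp$ of $Z^{(m)}$ onto $Z$, with $\varphi^\sharp\equiv\varphi\bmod x^{m-c}$, such that $\varphi\mapsto(\varphi^\sharp,\chi(\varphi)-f)$ is an isomorphism*
$$Z^{(m)}\simeq Z\times(x^m\mathbb C[\![x]\!])^n.$$
*If $\varphi$ ranges over a bounded family of holomorphic functions on a disk, then $\varphi^\sharp$ is holomorphic, bounded, and continuous in $\varphi$ on a smaller disk.*

*Proof.* Let $f'=\chi(\varphi)$ and $R'=\Lambda[\![x]\!][y]/(f')$. Since $x^c\in(f,f_y)$ and $f\in x^mR'$, we obtain $e\in R'$ with $ef_y=x^c$. Put $y^\sharp=y+x^{m-c}e\eta$. After division by $x^m$, the equation $f(x,y^\sharp)=0$ reads
$$\eta=-f/x^m+x^{m-2c}\eta^2P(\eta)$$
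for a polynomial $P$ over $R'$. This is a contraction, both $x$-adically and in the sup norm on a small disk. Its solution is zero when $f'=f$.

By Nakayama's lemma, $y\mapsto y^\sharp$ is an isomorphism $\Lambda[\![x]\!][y]/(f)\to R'$. A matrix has characteristic polynomial $f'$ exactly when it makes $\Lambda(\!(x)\!)^n$ an invertible module over the étale algebra $R'[1/x]$, and likewise for $f$. So for each $f'$, the rule $\varphi^\sharp=y^\sharp(\varphi)$ is a bijection between these two sets of matrices. ∎

### 2.4.

Let $\mathcal M(\Lambda)$ be the groupoid of projective $\Lambda[\![x]\!]$-modules $M$ of rank $n$ with an endomorphism $y$ of characteristic polynomial $f$. The stack $\mathcal M$ maps to $[\mathcal N/G]$ by $M\mapsto(M/xM,y)$. Let $\mathcal M^{\rm gen}$ parametrize $M$ together with $N$ generators over $\Lambda[\![x,y]\!]$.

As in [La], pinch $\mathbb P^1$ at points $p_1,\dots,p_b\ne\infty$ to get an integral curve $\mathcal C$ whose only singularity has complete local ring $R$. Let $\overline{\mathcal J}$ be the moduli scheme of rank-one torsion-free sheaves of degree zero on $\mathcal C$, trivialized at $\infty$. It is projective and irreducible of dimension $\delta$ [AIK].

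**Lemma 2.4.**

1. *The map $Z\to\mathcal M$ is a torsor under $G(\mathbb C[\![x]\!])$.*
2. *The cokernel map $W\to\mathcal M^{\rm gen}$ is a torsor under $\mathrm{SL}_N(\mathbb C[\![x,y]\!])$.*
3. *Completion at the singular point makes $\overline{\mathcal J}\to\mathcal M$ a torsor under $S^\times$.*

*Proof.* Part (1) is the choice of a basis.

For (2), put $\Lambda_r=\Lambda[x]/x^r$ and note that $f$ is invertible in $\Lambda_r(\!(y)\!)$. The lattice description of the affine Grassmannian says that a submodule of $\Lambda_r[\![y]\!]^N$ containing a power of $y$ times the whole module is finite projective if and only if its quotient is finite projective over $\Lambda_r$. Pass to the limit over $r$. Locally on $\Lambda$, the kernel of $\Lambda[\![x,y]\!]^N\to M$ is then the image of a square matrix $A$, and conversely. Both $\det A$ and the characteristic polynomial of $y$ generate the Fitting ideal of $M$. Uniqueness in Weierstrass preparation gives (2).

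For (3), recall that $M[1/x]$ is an invertible module over $\prod_i\Lambda(\!(\varpi_i)\!)$. By Beauville–Laszlo gluing [BL], sheaves on $\mathcal C_\Lambda$ with completion $M$ correspond to extensions of $M[1/x]$ to a line bundle on $(\mathbb P^1\setminus\{p_i\})_\Lambda$. Extensions exist étale-locally on $\Lambda$, by Gabber's formula [BČ, §1.2]
$$\mathrm{Pic}\,\Lambda(\!(\varpi)\!)\simeq\mathrm{Pic}\,\Lambda[\varpi^{-1}]\oplus\mathrm H^1_{\text{ét}}(\Lambda,\mathbb Z).$$
Two extensions differ by a line bundle on $\mathbb P^1_\Lambda$ trivialized on the formal neighborhoods of the $p_i$, and twisting by such a bundle adds its degree. Those of degree zero, trivialized at $\infty$ as well, form the group $S^\times$. ∎

### 2.5. Proof of Theorem 2

Let $\mathcal G\to\overline{\mathcal J}$ parametrize $N$-tuples that generate $M/xM$. It is a nonempty open subset of a vector bundle, so it is irreducible of dimension $\delta+nN$. By Lemmas 2.2–2.4:

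- $([\overline{\mathcal J}/T]\times_{\mathcal M}[W/\mathrm{SL}_N])\times\mathfrak m^k$ is a tower over both $[\mathcal G/T]$ and $\mathcal D_k$.
- $([\overline{\mathcal J}/T]\times_{\mathcal M}[Z/G])\times(x^m\mathbb C[\![x]\!])^n$ is a tower over both $[\overline{\mathcal J}/T]$ and $[Z_m/G]$, compatibly with the maps to $[\mathcal N/G]$.

Hence $\mathcal D_k$ is irreducible. Its dimension is $d$, because $\det$ is a submersion along the nonempty open subset of $W_k$ where $A(0)$ has corank one.

The stabilizer in $T$ of a point of $\mathcal G$ consists of automorphisms of $M$ that are trivial modulo $x$. These are pro-unipotent, so $T$ acts freely. Let $T_c\subset T$ be the compact torus. Lemma 2.1(1) gives
$$\mathrm H^{\rm BM}_{2d-i}(\mathcal D_k)\simeq\mathrm H^{\rm BM}_{2\delta+2nN-b-i}(\mathcal G/T_c).$$
Since $\overline{\mathcal J}$ is compact, base change and Lemma 2.1(2) give
$$\mathrm H_c^*(\mathcal G/T_c)=\mathcal H^*([\overline{\mathcal J}/T])\simeq\mathcal H^*(Z_m).$$
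Now dualize the first isomorphism and use (2.1). ∎

## 3. Stokes Flags

### 3.1.

In this section we describe $X=X(\beta_f)$ through the roots of $f$, and attach Hermitian metrics to its points.

Write $x=e^\zeta$ and $\zeta=s+i\theta$. By *the line $s_0$* we mean the line $s=s_0$. The roots $\lambda_1,\dots,\lambda_n$ of $f$ are convergent power series in $e^{\zeta/p}$ without constant term, for some $p$. Let $Q_a$ be the primitive of $\lambda_a$ in $\zeta$ without constant term. Let $\rho_1\le\dots\le\rho_n$ be the real parts of the $Q_a$, in order.

For $a\ne a'$, the difference $Q_a-Q_{a'}$ has a leading term $\alpha e^{\kappa\zeta}$ with $\kappa>0$. So $e^{-\kappa s}\mathrm{Re}(Q_a-Q_{a'})$ is real analytic in $t=e^{s/p}$ and $\theta$, and at $t=0$ its zeros in $\theta$ are simple. Hence, on some half-plane $s\le s_*$, these zero sets together form disjoint graphs $\theta=\theta_j(s)$, for $j\in\mathbb Z$. Each $\theta_j$ is analytic in $t$, and we index them so that
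$$\theta_j<\theta_{j+1},\qquad\theta_{j+\ell}=\theta_j+2\pi.$$
These are the *Stokes curves*. Let $\Omega_j$ be the closed sector between $\theta_j$ and $\theta_{j+1}$, and let $O_j$ be the interior of $\Omega_{j-1}\cup\Omega_j$.

Across $\theta_j$, the order of the $\mathrm{Re}\,Q_a$ changes by a permutation $w_j$ that reverses some consecutive blocks. Every $\arg(Q_a-Q_{a'})$ increases with $\theta$, so the $Q_a$ trace the positive braid that lifts $w_1,\dots,w_\ell$. Multiplying each coefficient of $e^{\kappa\zeta}$ by $\kappa^\tau$, for $0\le\tau\le1$, deforms the $Q_a$ into the $\lambda_a$ without collisions. So we may take this braid as $\beta_f$. Its number of crossings is the winding number $c$ of the discriminant.

Parametrize $\Omega_j$ by $(s,\tau)$, where $\theta=(1-\tau)\theta_j+\tau\theta_{j+1}$. Call a path *ascending* if the derivatives of $\rho_1,\dots,\rho_n$ along it are in strictly increasing order.

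**Lemma 3.1.** *After decreasing $s_*$, there is $v>0$ with the following property. A path $(s,\tau(s))$ in the interior of $\Omega_j$ is ascending if $\tau$ is constant or moves toward $\frac12$ with speed at most $v$. The path may also start on the boundary, if $\tau'\ne0$ there.*

*Proof.* Take a difference $P=\mathrm{Re}(Q_a-Q_{a'})$ that is positive inside $\Omega_j$. On this sector,
$$P=e^{\kappa s}U(t,\theta)\prod_l|\theta-\theta_l(s)|,$$
where the product is finite and $U$ is positive and analytic up to $t=0$. Each factor of the product is $(1-\tau)A_0+\tau A_1$, where $A_0,A_1\ge0$ are analytic in $t$. Thus $\partial_sA_i\ge-O(t)A_i$, and at fixed $\tau$ we get $\partial_s\log P\ge\kappa-O(t)$.

As $\tau$ moves toward $\frac12$ with unit speed, each factor has logarithmic derivative at least $-2$, and that of $U$ is bounded. So $P'\ge\kappa P/2$ along the path when $t$ and $v$ are small. If $P$ vanishes at the initial point, then $P'>0$ there because the zero is simple. ∎

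### 3.2.

Extend the flags of a point of $X$ to all $j\in\mathbb Z$ by $F_{j+\ell}=u^{-1}F_j$. We write $F^k$ for the $k$-dimensional step of a flag $F$. The relative position $w_j$ means that there is an *adapted basis* $(e_a)$ on $O_j$: ordering it by increasing $\mathrm{Re}\,Q_a$ gives $F_{j-1}$ on $\Omega_{j-1}$ and $F_j$ on $\Omega_j$.

Let $X^+$ be defined like $X$, but with $u\in G$ arbitrary. It is smooth of dimension $\dim G+c$.

**Lemma 3.2.** *The map $X^+\to G$ is smooth. Hence $q$ is smooth of relative dimension $c$.*

*Proof.* Suppose that the map fails to be a submersion at some point. Then $(F_0,\dots,F_\ell)\mapsto(F_0,uF_\ell)$, defined on all chains with the given relative positions, is not transverse to the diagonal there. So there is $\xi\ne0$ in the nilradical $\mathfrak n(F_0)$ such that the covector $(\xi,-u^{-1}\xi u)$ at $(F_0,F_\ell)$ kills all deformations of the chain.

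Moving the whole chain by $\mathfrak g$ shows that $\xi$ commutes with $u$. Moving $F_{j+1},\dots,F_\ell$ by the stabilizer of $F_j$ then shows that $\xi\in\mathfrak n(F_j)$. This holds for all $j\in\mathbb Z$.

Write $\xi$ in an adapted basis on $O_j$, and put
$$\psi=\max\{\mathrm{Re}(Q_a-Q_{a'})\mid\xi_{aa'}\ne0\}.$$
Inside $\Omega_j$, this equals $\max\{\rho_k-\rho_l\mid\xi F_j^l\not\subseteq F_j^{k-1}\}$, which is negative and independent of the basis. So $\psi$ descends to a subharmonic function on a punctured $x$-disk. It tends to $0$ at the origin, so it extends subharmonically with value $0$. This contradicts the mean value inequality. ∎

### 3.3.

We will need to correct approximate points of $X$. Let $g$ be the standard Hermitian metric on $\mathbb C^n$. Measure distances between subspaces by their orthogonal projections. For a tuple $z=(u,F_0,\dots,F_{\ell-1})$ with $u$ unipotent and the flags arbitrary, define:

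- $\mathrm{err}(z)$, the largest distance between $F_{j-1}^k$ and $F_j^k$, over $1\le j\le\ell$ and those $k$ at which a block of $w_j$ ends;
- $\mathrm{sep}(z)$, the minimum, over $1\le j\le\ell$ and $k,l\geq1$, of the $r$th largest singular value of $F_{j-1}^k\oplus F_j^l\to\mathbb C^n$, where $r$ is the rank of this map in relative position $w_j$.

Then $X=\{\mathrm{sep}>0,\ \mathrm{err}=0\}$. The function $|z|=2+\|u\|+1/\mathrm{sep}(z)$ is proper, semialgebraic, and $\mathrm U(n)$-invariant on $\{\mathrm{sep}>0\}$.

By Lemma 3.2, taking the nearest point with the same $u$ defines a retraction $\mathrm{ret}$ of a neighborhood of $X$ onto $X$. It is semialgebraic and $\mathrm U(n)$-equivariant. The Łojasiewicz inequality and the polynomial growth of semialgebraic functions [BCR, §2.6] give an integer $K$ such that:

**(S1)** If $\mathrm{err}(z)\le|z|^{-K}$, then $\mathrm{ret}(z)$ is defined, $|\mathrm{ret}(z)|\le2|z|$, and $\mathrm{dist}(z,\mathrm{ret}(z))\le|z|^K\mathrm{err}(z)^{1/K}$.

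**(S2)** For $z\in X$ and $1\le j\le\ell$, there is an adapted basis on $O_j$ whose matrix and inverse matrix have norm at most $|z|^K$.

### 3.4.

Let $\hbar>0$. For Hermitian metrics, write $h\approx_\varepsilon h'$ if $e^{-\varepsilon/\hbar}h\le h'\le e^{\varepsilon/\hbar}h$. Given a flag $F$, an increasing real vector $\rho$, and a metric $g'$, define
$$h[F,\rho;g'](w)=\sum_{k=1}^n\big(e^{2\rho_k/\hbar}-e^{2\rho_{k-1}/\hbar}\big)\,\mathrm{dist}_{g'}(w,F^{k-1})^2,\qquad\rho_0=-\infty.$$
We omit $g'$ when it is $g$. This metric is monotone and homogeneous in $g'$, and involves $F^k$ only when $\rho_k<\rho_{k+1}$. In a $g'$-orthonormal basis that splits $F$, it is $\sum_ke^{2\rho_k/\hbar}|w_k|^2$. We need two more properties:

**(M1)** If $h[F,\rho]\approx_\varepsilon h[F',\rho]$, then $\mathrm{dist}(F^k,F'^k)\le e^{(\varepsilon+\rho_k-\rho_{k+1})/\hbar}$.

**(M2)** If $\mathrm{dist}(F,F')\le e^{(\rho_1-\rho_n)/\hbar}$, then $h[F,\rho]$ and $h[F',\rho]$ agree up to a factor bounded in terms of $n$.

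For (M1), evaluate both metrics on a unit vector of $F'^k$. For (M2), write $F'=\gamma F$ with $\gamma$ unitary and $\|\gamma-1\|=O(\mathrm{dist}(F,F'))$.

Let $z\in X$. Call a family of metrics *equivariant* if translation by $2\pi i$ pulls it back by $u$. Let $(g_\theta)$ be the equivariant family that follows the geodesic from $g$ to $u^*g$ as $\theta$ runs from $0$ to $2\pi$. The *model metric* of $z$ is
$$h_z(\zeta)=h[F_j,\rho(\zeta);g_\theta]\qquad\text{for }\zeta\in\Omega_j.$$
It is equivariant, and continuous across the Stokes curves. The geodesic has length $O(\log|z|)$. So there is a constant $C_*$, depending only on $f$, such that almost everywhere,
$$\pm\hbar\,\partial_\theta h_z\le C_*h_z\qquad\text{whenever }|z|\le e^{1/\hbar}.\tag{3.1}$$

## 4. From Jets to Flags and Back

### 4.1.

In this section we finish the proof of Theorem 3 by constructing maps in both directions. They are only continuous, so we first extend $\mathcal H^*$ to topological spaces.

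Let $Y$ be a compact Hausdorff $\mathrm U(n)$-space with an equivariant map $\nu:Y\to\mathcal N$. The group acts freely on $Y\times_{\mathcal N}\mathcal N^{\rm gen}$. Let $\mathcal H^*(Y)$ be the compactly supported sheaf cohomology of the quotient.

A *morphism* $Y\to Y'$ is a pair of equivariant continuous maps $a:Y\to Y'$ and $\gamma:Y\to G$ such that $\nu'\circ a$ is pointwise a nonzero multiple of $\gamma\nu\gamma^{-1}$. We say that it *moves generators by* $\gamma$. It induces a proper map of the quotients above, hence a pullback. We use four standard facts.

**(H1)** Homotopic morphisms induce the same pullback.

**(H2)** $\mathcal H^*$ turns decreasing intersections of compact spaces into direct limits.

**(H3)** Let $Y$ be a $G$-variety over $\mathcal N$ with a proper, nonnegative, $\mathrm U(n)$-invariant semialgebraic function. Then $\mathcal H^*(Y)$ restricts isomorphically to all large sublevel sets, by semialgebraic triviality. This applies to $Z_m$ and $X$.

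**(H4)** Replacing $(a,\gamma)$ with $(\gamma'\cdot a,\gamma'\gamma)$, for an equivariant $\gamma':Y\to\mathrm U(n)$, does not change the pullback. If the target is a $G$-variety, then polar decomposition and (H1) allow $\gamma'$ to take values in $G$.

### 4.2.

For small $r>0$, let $\mathcal T(r,C)$ be the space of holomorphic maps $\varphi:\{|x|<r\}\to\mathfrak g$ with $\|\varphi\|\le C$ and $\varphi(0)$ nilpotent. It is compact under locally uniform convergence, and maps to $\mathcal N$ by $\varphi\mapsto\varphi(0)$. Let $\mathcal T_\sigma(r,C)$ be the closed subset where the coefficients of $\chi(\varphi)-f$ are at most $\sigma$ in absolute value on $|x|\le r/2$. By compactness, $\chi(\varphi)$ is close to $f$ on any given smaller disk when $\sigma$ is small.

We study the equation
$$\hbar\,\partial_\zeta\Phi=\varphi(e^\zeta)\,\Phi.\tag{4.1}$$
Since $\varphi(0)$ is nilpotent, every fundamental solution has the form $\Phi=\Psi(e^\zeta)\,u^{\zeta/2\pi i}$, where $\Psi$ is holomorphic and invertible on the disk and the monodromy $u$ is unipotent. The metrics $\Phi^*\Phi$ are equivariant, and
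$$\varphi(0)=\frac{\hbar}{2\pi i}\Psi(0)(\log u)\Psi(0)^{-1},\qquad\hbar\,\partial_\theta(\Phi^*\Phi)=\Phi^*\,i(\varphi-\varphi^*)\,\Phi.\tag{4.2}$$
The only WKB estimate we need is the following classical one.

**Lemma 4.1.** *Let $D(t)$ be a piecewise continuous diagonal matrix on a compact interval, with $\mathrm{Re}(D_{k+1}-D_k)$ bounded below by a positive constant. Let $\eta>0$. If $\sup\|E\|$ is small enough, independently of $\hbar$, then $\hbar w'=(D+E)w$ has a basis of solutions $w_1,\dots,w_n$ such that, for all $k$:*

1. *$w_k$ stays within angle $\eta$ of the $k$th axis, and $|\hbar(\log|w_k|)'-\mathrm{Re}\,D_k|\le\eta$;*
2. *at the final time, $w_1,\dots,w_k$ span the first $k$ axes.*

*Proof.* A graph $P$ over the first $k$ axes evolves by $\hbar P'=D_{>k}P-PD_{\le k}+O(\|E\|)$ while $\|P\|\le1$. So any fixed small ball around $P=0$ is backward invariant once $E$ is small enough. Hence the flag of solutions that is standard at the final time stays near the standard flag. Likewise, the flag that is opposite-standard at the initial time stays near the opposite flag. Intersect the two flags to get the lines $\mathbb Cw_k$. The growth rates follow from the equation. ∎

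On a fixed compact path in the region $s<\min(s_*,\log r)$, and for $\sigma$ small, the eigenvalues of $\varphi\in\mathcal T_\sigma(r,C)$ are uniformly separated. So $\varphi$ has an eigenframe along the path that is uniformly bounded together with its inverse and derivative. In this frame, (4.1) becomes $\hbar w'=(D+E)w$, where $D$ consists of the derivatives of the $Q_a$ along the path and $E\to0$ uniformly as $\sigma,\hbar\to0$. Thus Lemma 4.1 applies on ascending paths.

### 4.3. From Jets to Flags

**Proposition 4.2.** *Given $r$ and $C$, there is $s_1<\min(s_*,\log r)$ with the following property. For every $\varepsilon\in(0,1)$, there are $s_0<s_1$ and $\sigma>0$, and morphisms*
$$\mathrm{St}_\hbar:\mathcal T_\sigma(r,C)\to X$$
*depending continuously on small $\hbar$, such that for $z=\mathrm{St}_\hbar(\varphi)$ and the solution $\Phi$ with $\Phi(s_0)=1$:*

1. *$|Q_a|\le\varepsilon$ on the line $s_0$;*
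2. *the unipotent element of $z$ is the monodromy of $\Phi$, and generators are moved by $\Psi(0)^{-1}$;*
3. *$|z|\le e^{\varepsilon/\hbar}$, and $\Phi^*\Phi\approx_\varepsilon h_z$ on the line $s_1$.*

*Proof.* Fix $s_3<\min(s_*,\log r)$ and put $s_2=s_3-1/v$. Let $\alpha>0$ be a lower bound for the nonzero differences $\rho_{k+1}-\rho_k$ at the points where the line $s_2$ meets the Stokes curves. Choose $s_1<s_2$ so that $\rho_n-\rho_1<\alpha/2K$ on the line $s_1$.

Let $\eta>0$ be small, and choose $s_0<s_1$ so that $|\lambda_a|,|Q_a|\le\eta$ on the line $s_0$. Below, the constants in $O(\eta)$ are independent of $\eta$ and $s_0$. All claims are made for $\theta$ in a fixed bounded range, and for $\sigma,\hbar$ small in terms of $\eta$ and $s_0$. Gronwall's inequality in an eigenframe gives
$$\Phi^*\Phi\approx_{O(\eta)}g\quad\text{on the line }s_0.\tag{4.3}$$
In particular, $\|u\|\le e^{O(\eta)/\hbar}$.

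Let $\zeta_j\in\Omega_j$ be the point $(s_3,\frac12)$. Order the eigenlines of $\varphi$ at $\zeta_j$ by increasing $\mathrm{Re}\,Q_a$, and let $F_j$ be the preimage of the resulting flag under $\Phi(\zeta_j)$. Then $F_{j+\ell}=u^{-1}F_j$. We claim that
$$\Phi^*\Phi\approx_{O(\eta)}h[F_j,\rho]\quad\text{on the parts of the lines $s_1,s_2$ in }\Omega_j.\tag{4.4}$$
Both sides vary with speed $O(1/\hbar)$ in $\theta$, by (4.2). So it suffices to check a finite $\eta$-dense set of interior points. By Lemma 3.1, each lies on an ascending path from the line $s_0$ to $\zeta_j$, on which $\tau$ is constant up to $s_2$ and linear afterward. Lemma 4.1 gives a basis that splits $F_j$ and whose images under $\Phi$ remain uniformly independent along the path. Normalized to have length one initially, these images have lengths $e^{(\rho_k+O(\eta))/\hbar}$. By (4.3), the metric that makes the basis orthonormal is $\approx_{O(\eta)}g$. This proves (4.4).

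Put $z'=(u,F_0,\dots,F_{\ell-1})$. Apply (4.4) from both sides at the point where the line $s_2$ meets $\theta_j$. Then (M1) gives
$$\mathrm{err}(z')\le e^{(-\alpha+O(\eta))/\hbar}.$$

Next, let $\zeta$ be the point where the line $s_0$ meets $\theta_j$. By Lemma 3.1, there are ascending paths from $\zeta$ to both $\zeta_{j-1}$ and $\zeta_j$. By Lemma 4.1, the flags $\Phi(\zeta)F_{j-1}$ and $\Phi(\zeta)F_j$ are arbitrarily close to two flags in relative position $w_j$ spanned by the eigenframe at $\zeta$. With (4.3), this gives $\mathrm{sep}(z')\ge e^{-O(\eta)/\hbar}$. Hence $|z'|\le e^{O(\eta)/\hbar}$.

For small $\eta$, (S1) lets us define $\mathrm{St}_\hbar(\varphi)=\mathrm{ret}(z')$. The retraction moves the flags by at most $e^{(-\alpha/K+O(\eta))/\hbar}$. By (M2) and the choice of $s_1$, the estimate (4.4) survives on the line $s_1$. Finally, $g_\theta\approx_{O(\eta)}g$, so (3) holds once $\eta$ is small compared to $\varepsilon$. Every step is continuous and $\mathrm U(n)$-equivariant. ∎

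### 4.4. From Flags to Jets

Fix $s_1<s_*$ and $C_1\ge C_*$. Let $z\in X$, and let $h$ be a smooth equivariant family of metrics on the line $s_1$. For $\varepsilon\le1$, call $(z,h)$ *$\varepsilon$-admissible* if
$$|z|\le e^{\varepsilon/\hbar},\qquad h\approx_\varepsilon h_z,\qquad\pm\hbar\,\partial_\theta h\le C_1h.$$
These conditions are convex in $h$.

The Iwasawa decomposition of the loop group [PS, Thm. 8.1.1] has the following consequence. A smooth loop of positive-definite matrices is uniquely $\Psi^*\Psi$, where $\Psi$ is smooth and invertible on the closed disk, holomorphic inside, and positive-definite at $0$. Moreover, $\Psi$ depends continuously on the loop.

Apply this to the pullback of $h$ by $u^{-\zeta/2\pi i}$, which is periodic. We get $\Phi=\Psi u^{\zeta/2\pi i}$ on $s\le s_1$, with $\Phi^*\Phi=h$ on the boundary. Define $\varphi=\varphi(z,h)$ by (4.1), and move generators by $\Psi(0)$.

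**Proposition 4.3.** *We have $\varphi(z,h)\in\mathcal T(e^{s_1}/2,C_2)$, where $C_2$ depends only on $C_1$ and $n$. As $\varepsilon,\hbar\to0$, uniformly over $\varepsilon$-admissible pairs:*

1. *$\Phi^*\Phi\approx_{o(1)}h_z$ on each compact subset of $s\le s_1$;*
2. *$\chi(\varphi)\to f$ locally uniformly.*

*Proof.* By (4.2), $\|\varphi-\varphi^*\|\le C_1$ on the boundary circle, hence on the disk. The Schwarz integral formula then bounds $\varphi-\varphi(0)$ on the disk of half the radius. Since $\varphi(0)$ is nilpotent, $\|\varphi(0)-\varphi(0)^*\|^2=2\|\varphi(0)\|^2$ in the Hilbert–Schmidt norm. This gives $C_2$.

For (1), let $\psi(\zeta)$ be $\hbar$ times the logarithm of the norm of $\Phi(\zeta):(\mathbb C^n,h_z(\zeta))\to(\mathbb C^n,g)$. It is periodic, and at most $\varepsilon$ on the line $s_1$.

We first bound $\psi$ crudely. We have $\|\Psi^{\pm1}\|\le e^{O(1)/\hbar}$ on the boundary circle, hence inside. The entries of $u^{\zeta/2\pi i}$ are polynomials in $u$ and $\zeta$. So there is a constant $C'$ such that, for every $s_0<s_1$, we have $\psi\le C'$ on the line $s_0$ once $\hbar$ is small in terms of $s_0$.

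Next we show that $\psi$ is nearly subharmonic. Choose adapted bases as in (S2), with matrices $P_j$, and extend them equivariantly to all $j$. On $O_j$, the function
$$\psi_j=\hbar\log\big\|\Phi\,P_j\,\mathrm{diag}(e^{-Q_a/\hbar})\big\|$$
is subharmonic, and $|\psi-\psi_j|\le\eta$ for some positive $\eta=O(\varepsilon+\hbar)$. On the strip $s_0\le s\le s_1$, fix a periodic family of smooth cutoffs $\chi_j$ with values in $[0,1]$, vanishing near and beyond the two sides of $O_j$, such that $\max_j\chi_j=1$. For a constant $C''$ depending only on the cutoffs,
$$\max_j(\psi_j+3\eta\chi_j)+C''\eta s^2$$
is periodic and subharmonic. Indeed, the $j$th term does not attain the maximum near the sides of $O_j$. The maximum principle gives
$$\psi\le C'\,\frac{s_1-s}{s_1-s_0}+O_{s_0}(\varepsilon+\hbar).$$
Let $\varepsilon,\hbar\to0$ and then $s_0\to-\infty$. We get $\psi\le o(1)$ on compact sets. The same argument applies to $\Phi^{-1}$, which proves (1).

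For (2), it suffices to consider a sequence along which $\varphi$ converges to some $\varphi_0$. Work on a small disk in some $O_j$, with adapted basis $(e_a)$. The vector $w=e^{-Q_a/\hbar}\Phi e_a$ satisfies $\hbar w'=(\varphi-\lambda_a)w$, and $\hbar\log|w|\to0$ uniformly by (1).

Suppose that $\varphi_0-\lambda_a$ is invertible at some point. Then $|w|\le C\hbar|w'|$ on a fixed disk around it. By Cauchy's estimate, the maximum of $|w|$ on concentric disks at least doubles whenever the radius grows by $2C\hbar$. This contradicts $\hbar\log|w|\to0$. So all $n$ distinct functions $\lambda_a$ are eigenvalues of $\varphi_0$, and $\chi(\varphi_0)=f$. ∎

Let $\bar h_z$ be the convolution in $\theta$ of $h_z$, on the line $s_1$, with a fixed mollifier rescaled to width $\hbar$. By (3.1), it agrees with $h_z$ up to a bounded factor. So for small $\hbar$, the pair $(z,\bar h_z)$ is $\varepsilon$-admissible whenever $|z|\le e^{\varepsilon/\hbar}$. Put
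$$\mathrm{RH}_\hbar(z)=\varphi(z,\bar h_z).$$

### 4.5. Proof of Theorem 3

Smoothness was proved in Lemma 3.2. Let $j_m$ denote truncation modulo $x^m$, and view points of $Z_m$ as polynomials. Fix sublevel sets $Z^0\subseteq Z_m$ and $X^0\subseteq X$ that are large in the sense of (H3).

By Lemma 2.3, $\sharp$ maps $Z^0$ into some $\mathcal T_0(r_0,C_0)$. The composite $j_m\sharp:Z^0\to Z_m$ is homotopic to the inclusion along straight lines. Indeed, since $2(m-c)\ge m$, the characteristic polynomial is affine modulo $x^m$ on the segment from $\varphi$ to $\varphi^\sharp$, and it equals $f$ at both ends.

Take $s_1$ from Proposition 4.2 for $(r_0,C_0)$. Take $C_1\ge\max(C_*,2C_0)$, and take $r=e^{s_1}/2$ and $C_2\ge C_0$ as in Proposition 4.3. Given $\xi\in\mathcal H^*(Z_m)$, the class $j_m^*\xi$ on $\mathcal T_0(r,C_2)$ extends by (H2) to a class $\tilde\xi$ on some $\mathcal T_\sigma(r,C_2)$ with $\sigma>0$. For small $\hbar$, define
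$$\Theta(\xi)=\mathrm{RH}_\hbar^*\tilde\xi\in\mathcal H^*(X^0)=\mathcal H^*(X).$$
By Proposition 4.3(2), (H1), and (H2), this is independent of $\tilde\xi$ and of small $\hbar$. So $\Theta$ is a graded linear map. We show that it is bijective.

*Injectivity.* Suppose that $\Theta(\xi)=0$. Choose $\varepsilon$ so that, for small $\hbar$, every $\varepsilon$-admissible pair gives a point of $\mathcal T_\sigma(r,C_2)$. Then $\mathrm{RH}_\hbar^*\tilde\xi$ is defined on all of $\{|z|\le e^{\varepsilon/\hbar}\}$, and vanishes there by (H3).

Apply Proposition 4.2 with this $\varepsilon$. For $\varphi\in\sharp(Z^0)$ and $z=\mathrm{St}_\hbar(\varphi)$, the pairs
$$\big(z,\ (1-\tau)\Phi^*\Phi+\tau\bar h_z\big),\qquad0\le\tau\le1,$$
are all $\varepsilon$-admissible. They define a homotopy in $\mathcal T_\sigma(r,C_2)$. At $\tau=1$, we get $\mathrm{RH}_\hbar\mathrm{St}_\hbar(\varphi)$. At $\tau=0$, uniqueness of the factorization returns $\varphi$ up to a unitary change of frame. By (H1) and (H4),
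$$\xi|_{Z^0}=\sharp^*\tilde\xi=\sharp^*\,\mathrm{St}_\hbar^*\,\mathrm{RH}_\hbar^*\tilde\xi=0.$$
So $\xi=0$.

*Surjectivity.* Choose a large sublevel set $Z^1\subseteq Z_m$ that contains $j_m\mathcal T_0(r,C_2)$. By Lemma 2.3, there are $r'\le r$ and $C'\ge C_2$ such that $\mathcal T_0(r',C')$ contains $\sharp(Z^1)$ and the homotopy
$$\big((1-\tau)\varphi+\tau j_m\varphi\big)^\sharp,\qquad\varphi\in\mathcal T_0(r,C_2).\tag{4.5}$$
Apply Proposition 4.2 to $(r',C')$. It gives $s_1'$ and then, for an $\varepsilon$ to be chosen below, $s_0'$ and morphisms $\mathrm{St}'_\hbar$.

Let $\vartheta\in\mathcal H^*(X)$. The class $\vartheta'=(\mathrm{St}'_\hbar)^*\vartheta$ is independent of $\hbar$ by (H1). Define $\xi\in\mathcal H^*(Z_m)$ by $\xi|_{Z^1}=\sharp^*\vartheta'$. By (4.5), $j_m^*\xi$ and $\vartheta'$ agree on $\mathcal T_0(r,C_2)$. So we may use $\vartheta'$ as $\tilde\xi$, and
$$\Theta(\xi)=(\mathrm{St}'_\hbar\mathrm{RH}_\hbar)^*\vartheta.$$
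It remains to compare $\mathrm{St}'_\hbar\mathrm{RH}_\hbar$ with the inclusion of $X^0$ in $X$.

Let $z=(u,(F_j))\in X^0$, let $\Phi$ be the solution that defines $\mathrm{RH}_\hbar(z)$, and put $\gamma=\Phi(s_0')$. The normalized solution is $\Phi\gamma^{-1}$. So the composite moves generators by $\gamma$, and sends $z$ to $\gamma\cdot z'$ for a point $z'=(u,(F_j'))$ with the same $u$.

Propositions 4.2(1) and 4.3(1) give $\gamma^*g\approx_{O(\varepsilon)}g$ for small $\hbar$. Propositions 4.2(3) and 4.3(1) then give
$$h[F'_j,\rho]\approx_{O(\varepsilon)}\Phi^*\Phi\approx_{o(1)}h[F_j,\rho]$$
at the point $(s_1',\frac12)$ of $\Omega_j$, for $0\le j<\ell$. The $\rho_k$ are distinct at these points, which do not depend on $\varepsilon$. Choose $\varepsilon$ small compared to their differences. By (M1), $z'\to z$ uniformly on $X^0$ as $\hbar\to0$.

Join $F_j'$ to $F_j$ by short geodesics and apply $\mathrm{ret}$. This is a homotopy from $z'$ to $z$ that fixes $u$. By (H1) and (H4), $\Theta(\xi)=\vartheta$. ∎

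## 5. Soergel Bimodules and Springer Theory

### 5.1.

In this section we prove Theorem 4 and deduce Theorem 1. Let $\mathcal B$ be the flag variety. In $\mathrm D_G^b(\mathcal B\times\mathcal B)$, let $\mathbf 1$ be the constant sheaf on the diagonal. Let $B_i$ be the constant sheaf on the pairs of flags that agree outside dimension $i$. A *Bott–Samelson object* is a convolution of the $B_i$.

Let $\mathbb S=\mathbb C[t_1,\dots,t_n]$, with $\deg t_i=2$. By Soergel's theorem [So], equivariant cohomology is a monoidal functor from Bott–Samelson objects to graded $\mathbb S$-bimodules, and is bijective on $\mathrm{Hom}^*$. It sends the restriction $B_i\to\mathbf 1$ to the multiplication $\mathbb S\otimes_{\mathbb S^{(i,i+1)}}\mathbb S\to\mathbb S$. We identify objects with their bimodules. The dual $B^\vee=\mathrm{Hom}_{\mathbb S}(B,\mathbb S)$ is again Bott–Samelson up to shift.

Put $\mathbb S_N=\mathbb S/(t_1^N,\dots,t_n^N)$. Composition gives a pairing
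$$\mathrm{Hom}^*(B,\mathbf 1)\times\mathrm{Hom}^*(\mathbf 1,B)\to\mathbb S\to\mathbb S_N.\tag{5.1}$$
Since $\mathbb S_N$ is Gorenstein, its two radicals do not change if we then take the coefficient of $(t_1\cdots t_n)^{N-1}$. So the two quotients by the radicals are dual vector spaces. We will identify one algebraically and the other geometrically. Let $\mathrm{kr}$ be the functor of Appendix A.

**Lemma 5.1.** *Naturally in $B$, and up to fixed shifts, $\mathrm{kr}(B^\vee)\simeq\mathrm{kr}(B)^*$, and $\mathrm{kr}(B)$ is the quotient of $\mathrm{Hom}^*(\mathbf 1,B)$ by the radical of (5.1).*

*Proof.* The $\mathbb Z/2$-graded complex that defines $\mathrm{kr}(B)$ is finite free over $\mathbb S$, with finite-dimensional homology. By self-duality of the exterior algebra, its $\mathbb S$-dual is the complex that defines $\mathrm{kr}(B^\vee)$. Local duality gives the first claim.

By (A.1), $\mathrm{kr}(B)$ is spanned by the images of $1\in\mathbb S_N=\mathrm{kr}(\mathbf 1)$ under maps $\mathbf 1\to B$. Apply this to $B^\vee$ and dualize. We find that an element of $\mathrm{kr}(B)$ killed by all maps $B\to\mathbf 1$ is zero. These two statements give the second claim. ∎

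### 5.2.

Let $\mathrm{CH}:\mathrm D_G^b(\mathcal B\times\mathcal B)\to\mathrm D^b_G(G)$ be pullback along the smooth map $(u,F)\mapsto(F,u^{-1}F)$, followed by pushforward to $G$. Identify $\mathcal N$ with the unipotent variety, and let $\iota:\mathcal N\to G$ be the inclusion. Put
$$\mathrm{ch}=\iota^*\mathrm{CH},\qquad E^*(-)=\mathrm{Hom}^*_G(\mathrm{ch}(-),\mathcal K).$$
Thus $\mathrm{CH}(\mathbf 1)$ is the Grothendieck–Springer sheaf and $\mathrm{ch}(\mathbf 1)$ is the Springer sheaf. The latter has $\delta_0[-n(n-1)]$ as a summand, where $\delta_0$ is the skyscraper at $0$.

For $B$ Bott–Samelson, the decomposition theorem makes $\mathrm{CH}(B)$ a sum of shifts of unipotent character sheaves. For $\mathrm{GL}_n$, all of these occur in the Grothendieck–Springer sheaf [Lu]. Therefore:
$$\mathrm{CH}(B)\text{ is a summand of a finite sum of shifts of }\mathrm{CH}(\mathbf 1).\tag{5.2}$$

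**Lemma 5.2.** *As an $\mathbb S$-module, $E^*(\mathbf 1)\simeq\mathbb S_N$, with generator $\kappa$ in degree $n$. Both its lowest and its highest degree come from the summand $\delta_0[-n(n-1)]$.*

*Proof.* Let $H\subset G$ be the diagonal torus, and let $\mathfrak n^\pm$ be the strictly upper and lower triangular matrices, with inclusions $i_\pm$ into $\mathcal N$. These are the attracting and repelling sets of a regular cocharacter of $H$, whose only fixed point in $\mathcal N$ is $0$. Adjunction and Braden's theorem [Br] give $\mathbb S$-linear isomorphisms
$$E^j(\mathbf 1)\simeq\mathrm H_H^{j+n(n-1)}(\mathfrak n^+,i_+^!\mathcal K)\simeq\mathrm H_{H,c}^{j+n(n-1)}(\mathfrak n^-,i_-^*\mathcal K).$$

The part of $\mathcal N^{\rm gen}$ over $\mathfrak n^-$ is a torsor under the lower triangular Borel subgroup. Its base is the variety $P$ of chains of submodules $\mathbb C[\![y]\!]^N=L_0\supset\dots\supset L_n$ with one-dimensional quotients. The Borel subgroup modulo the compact torus is $\mathbb R^{n^2}$. Hence $E^j(\mathbf 1)\simeq\mathrm H^{j-n}(P)$, with $t_i$ acting by $\pm c_1(L_{i-1}/L_i)$.

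Now $P$ is an iterated projectivization of the rank-$N$ bundles $L_i/yL_i$. These are trivial in $K$-theory, because $L_0/L_i\simeq yL_0/yL_i$. So $\mathrm H^*(P)=\mathbb S_N$.

Similarly, contraction by scaling gives $\mathrm{Hom}_G^*(\delta_0,\mathcal K)=\mathrm H^*_{G,c}(\mathcal N,\mathcal K)$. So the skyscraper summand contributes $\mathrm H^{j-n}(\mathcal N^{\rm gen}/G)$ to $E^j(\mathbf 1)$. This quotient is the punctual Quot scheme of $\mathbb C[\![y]\!]^N$, which is projective of dimension $n(N-1)=\dim P$. It therefore has cohomology in both extreme degrees, where $\mathrm H^*(P)$ is one-dimensional. ∎

**Lemma 5.3.** *Let $B$ be Bott–Samelson, and allow maps of any degree. Every map $\mathrm{ch}(B)\to\delta_0$ factors through $\mathrm{ch}$ of a map $B\to\mathbf 1$. Every map $\delta_0\to\mathrm{ch}(B)$ factors through $\mathrm{ch}$ of a map $\mathbf 1\to B$.*

*Proof.* By Yoneda's lemma, it suffices to give natural isomorphisms, up to shift,
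$$\mathrm{Hom}^*(\mathrm{ch}(B),\delta_0)\simeq\mathrm{Hom}^*(B,\mathbf 1),\qquad\mathrm{Hom}^*(\delta_0,\mathrm{ch}(B))\simeq\mathrm{Hom}^*(\mathbf 1,B).$$
By base change, the stalk of $\mathrm{CH}(B)$ at the identity is the cohomology of the $*$-restriction of $B$ to the diagonal. Up to shift, the costalk is that of the $!$-restriction. This gives the first isomorphism. It gives the second with $\iota^!$ in place of $\iota^*$.

Pull back the class of the point $\chi(1)$ in the smooth variety $G/\!/G$ to a class in $\mathrm H^{2n}_{\mathcal N}(G)$. It defines a natural transformation $\iota^*\to\iota^![2n]$. On the Grothendieck–Springer space, this class becomes $n!$ times the Thom class of the Springer resolution. So the transformation is an isomorphism on $\mathrm{CH}(\mathbf 1)$, hence on $\mathrm{CH}(B)$ by (5.2). ∎

**Proposition 5.4.** *The map $p\mapsto p^*\kappa$ identifies $E^*(B)$ with the quotient of $\mathrm{Hom}^*(B,\mathbf 1)$ by the radical of (5.1). Hence $E^*(B)\simeq\mathrm{kr}(B^\vee)$, naturally in $B$.*

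*Proof.* By (5.2), each $\xi\in E^*(B)$ is a sum of maps that factor through $\mathrm{ch}(\mathbf 1)$. By Lemma 5.2, these factor through $\kappa$, and so through $\delta_0$. By Lemma 5.3, they are pulled back from $E^*(\mathbf 1)=\mathbb S\kappa$ along maps $B\to\mathbf 1$. This proves surjectivity.

If $\xi\ne0$, then by (5.2), some composite $\mathrm{ch}(\mathbf 1)\to\mathrm{ch}(B)\xrightarrow{\xi}\mathcal K$ is nonzero. After multiplying by an element of $\mathbb S$, we may assume that it lies in the socle of $\mathbb S_N$. By Lemma 5.2, it is then nonzero on the skyscraper summand. By Lemma 5.3, $\xi$ has nonzero pullback along some map $\mathbf 1\to B$. So the kernel of $p\mapsto p^*\kappa$ is exactly the radical. The last claim follows from Lemma 5.1. ∎

### 5.3. Proof of Theorem 4

Write $\beta$ as a word of length $c$ in the standard generators. Let $\Delta\in\mathrm D_G^b(\mathcal B\times\mathcal B)$ be the $!$-pushforward of the constant sheaf from the open Bott–Samelson variety of this word. Then $\mathrm{ch}(\Delta)=q_!\mathbb C$.

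The boundary of that variety has normal crossings. So $\Delta$ has a finite filtration with graded pieces $\bigoplus_{|I|=h}B_I[h-c]$, where $B_I$ is the Bott–Samelson object of the subword $I$. The connecting maps are the signed restrictions. We get a spectral sequence
$$\bigoplus_{|I|=h}E^r(B_I)\Longrightarrow E^{r+h-c}(\Delta).$$
By Proposition 5.4, its first page is the Khovanov–Rozansky complex of $\beta$, with $h$ the homological degree.

All these constructions lift to mixed sheaves, so the differentials preserve weights. The fibers of Bott–Samelson maps are paved by affine spaces, so $\mathrm{Hom}^r(B_I,\mathbf 1)$ is pure of weight $r$. By Proposition 5.4, $E^r(B_I)$ is pure of weight $r+r_0$, where $r_0$ depends only on the weight of $\kappa$. The higher differentials change $r$, so they vanish.

It remains to match gradings. By Lemma 5.2, $E^*(\mathbf 1)$ is centered in degree $nN$. So in the conventions of Appendix A, the quantum degree is $j=(N-1)c+nN-r$. If $r+h-c=2nN-n-c-i$, then $j-h=i+(N-1)(c-n)$. ∎

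### 5.4. Proof of Theorem 1

By Lemma 3.2, $q^!=q^*[2c]$. So Theorems 2 and 3, with (2.1), give
$$\mathrm H_c^{2d-i}(\mathcal D_k)\simeq\mathcal H^{c-n+2nN-i}(X(\beta_f))\simeq\mathrm{Hom}_G^{2nN-n-c-i}(q_!\mathbb C,\mathcal K).$$
Now apply Theorem 4 and $c-n=\mu-1$. ∎

## 6. Examples

### 6.1.

Take $N=2$ and $f$ unibranch, and record the degree $i$ of Theorem 1 by a variable $\mathsf z$. By §2.5, we may compute with $[\mathcal G/T]$. Up to affine spaces, its fiber over a module $M$ is $\mathbb P^1$ if $M$ is cyclic, $\mathrm{PGL}_2$ if $M$ needs two generators, and empty otherwise.

**Example 6.1.** Let $f=y^2-x^{2\delta+1}$. Then $\overline{\mathcal J}$ has one affine cell in each codimension $0,\dots,\delta$. Modules in the open cell are cyclic, and the others need two generators. The strata contribute
$$1+\mathsf z^2+\sum_{l=1}^{\delta}\mathsf z^{2l}(1+\mathsf z^3).$$
This is the collapsed Khovanov polynomial of the $(2,2\delta+1)$ torus knot, so no cancellation occurs. Up to homotopy, the strata are one copy of $S^2$ and $\delta$ copies of $\mathrm{SO}(3)$. These are the components of the $\mathrm{SU}(2)$ representation variety that Kronheimer–Mrowka compared with Khovanov homology in [KM].

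**Example 6.2.** Let $f=y^3-x^4$. The five cells tabulated in [KT, §4] have codimensions $0,1,1,2,3$, and their modules need $1,2,2,2,3$ generators. The strata contribute
$$1+\mathsf z^2+(2\mathsf z^2+\mathsf z^4)(1+\mathsf z^3).$$
This agrees, under $i=j-h-5$, with the Khovanov polynomial of the $(3,4)$ torus knot:
$$\mathsf q^5+\mathsf q^7+\mathsf t^2\mathsf q^9+\mathsf t^3\mathsf q^{13}+\mathsf t^4(\mathsf q^{11}+\mathsf q^{13})+\mathsf t^5(\mathsf q^{15}+\mathsf q^{17}).$$

### 6.2.

Recall the gap function $\dim(SM/M)$ of [KT]. In both examples, we recover the full bigrading by assigning homological degree
$$h=2\big(\delta-\dim(SM/M)\big)+p-w$$
to a class of weight $w$ in $\mathrm H_c^p$ of the stratum of $M$. We leave open whether the gap and weight filtrations determine $h$ for every germ.

## Appendix A. Conventions on Link Homology

### A.1.

Let $B$ be a Bott–Samelson bimodule, and write $t_i,t_i'$ for the left and right actions. On $B\otimes\bigwedge(\vartheta_1,\dots,\vartheta_n)$, put
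$$d_+=\sum_i(t_i-t_i')\,\partial_{\vartheta_i},\qquad d_-=\sum_i\frac{t_i^{N+1}-t_i'^{N+1}}{t_i-t_i'}\,\vartheta_i.$$
Their sum squares to zero, because symmetric polynomials act equally on both sides of $B$. Let $\mathrm{kr}(B)$ be its homology. It is the finite-dimensional space that [KR] assign to the closed braid graph of $B$, and their edge maps are induced by the standard bimodule maps; see [Ra, We, Be]. In particular, $\mathrm{kr}(\mathbf 1)=\mathbb S_N$.

Rasmussen shows that the $d_-$-homology of the $d_+$-homology is concentrated in a single exterior degree, which in this presentation is $n$ [Ra, §5]; see also [MG]. The $d_+$-cycles in that degree form $\mathrm{Hom}^*(\mathbf 1,B)$. Hence:
$$\text{the natural map }\mathrm{Hom}^*(\mathbf 1,B)\to\mathrm{kr}(B)\text{ is surjective.}\tag{A.1}$$

### A.2.

For a positive braid with $c$ crossings, form the tensor product of the complexes $\mathbf 1\to B_i^\vee$ dual to multiplication, with $\mathbf 1$ in homological degree $0$. Then $\mathrm{KR}_N$ is the homology of the complex obtained by applying $\mathrm{kr}$ termwise.

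Each $t_i$ has quantum degree $-2$, and the differential preserves quantum degree. The term $\mathrm{kr}(\mathbf 1)$ is centered in quantum degree $(N-1)c$. This agrees with [KR] up to their choice of mirror and of signs for the gradings. For $N=2$, the positive trefoil has Poincaré polynomial $\mathsf q+\mathsf q^3+\mathsf t^2\mathsf q^5+\mathsf t^3\mathsf q^9$.
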